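\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Wb}{\mathbb W}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
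\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\loc}{{\operatorname{loc}}}
\newcommand{\one}{\mathds 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tree}{\mathsf t}
\newcommand{\wt}{\mathsf w}
\newcommand{\st}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sip}[2]{(\!(#1,#2)\!)}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step} #1.}
\newcommand{\introheading}[1]{\par\medskip\noindent\textbf{#1.}\par\nobreak\smallskip}

\title[Convergence of the virial series for sedimentation]{Batchelor's formula to all orders and convergence of the virial series for sedimentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the mean settling speed of a stationary random suspension of rigid spheres in a Stokes fluid, in dimension $d>2$. Duerinckx and Gloria recently justified Batchelor's two-particle formula for uniformly separated spheres. For Poisson-like statistics at volume fraction $\phi$, their error is $O(\phi^{3/2})$.

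We remove the separation assumption, obtain the optimal error $O(\phi^2)$ together with its analogue for clustered suspensions, and extend the expansion to every order. We then show that the full cluster expansion converges to the mean settling speed under a summability condition on the correlation functions. In particular, the mean settling speed of the equilibrium hard-sphere gas is an analytic function of $\phi$ near $0$.

The error estimates come from an exact energy identity for the truncated flow. Convergence is obtained by writing the densities of the suspension as moments of a gas of separated polymers with small complex weights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\allowdisplaybreaks

\section{Introduction and main results}

This paper concerns the low-density expansion of the speed at which a homogeneous suspension of rigid spheres settles in a viscous fluid. Batchelor~\cite{Bat} predicted that, for equilibrium hard spheres in three dimensions, this speed is the Stokes velocity multiplied by $1-6.55\phi+\ldots$, where $\phi$ is the volume fraction. The two-particle formula behind this number was first proved by Duerinckx and Gloria~\cite{DG26}. Their theorem requires a fixed positive gap between particles, which excludes the hard-sphere gas itself. It stops at second order, and its error is larger than the expected three-particle term.

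We prove two results. Theorem~\ref{th:exp} gives the expansion to any order, for spheres that may be arbitrarily close, with a remainder of the size of the next term. Theorem~\ref{th:conv} shows that the whole series converges when the correlations are summable in the usual sense of statistical mechanics. The latter applies to hard spheres at low density; see Corollary~\ref{cor:HS}.

\subsection{Model and main results}
Throughout, $d>2$ and $e\in\R^d$ is a unit vector, the direction of gravity. We write $B_r(x)$ for open balls, with $B_r=B_r(0)$, $B(x)=B_1(x)$, $B=B_1$, and we set $\langle x\rangle:=1+|x|$. For a finite set $X$ we set $\langle X\rangle:=1+\diam X$.

\introheading{Particle ensemble and correlations}
A subset of $\R^d$ is called \emph{hardcore} if its points are at mutual distance at least~$2$. Let $\Pc$ be a stationary hardcore point process of intensity $\lambda>0$, and put
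\[\Ic:=\Pc+B,\qquad \phi:=\lambda|B|.\]
We call $\Pc$ \emph{uniformly separated} if its points are at mutual distance at least $2(1+\delta)$ for some deterministic $\delta>0$. This is assumed in~\cite{DG26}, but not here.

The $n$-point densities $f_n$ and correlation functions $h_n$ are viewed as functions $f,h$ of a finite set. They are related by $h_1=f_1=\lambda$ and
\begin{equation}\label{eq:fh}
f(X)=\sum_{\pi}\prod_{H\in\pi}h(H),
\end{equation}
where $\pi$ runs over the partitions of $X$. All densities that we use are assumed to be bounded functions. We write $\int F\,dX:=\sum_n\frac1{n!}\int F(\{x_1,\ldots,x_n\})\,dx_1\ldots dx_n$. If $F$ is translation invariant, $\int^\circ$ denotes the same expression with $x_1$ fixed at $0$ instead of being integrated.

\introheading{Mean settling speed}
A field $u$ is \emph{rigid} in an open set if its symmetric gradient $\D(u)$ vanishes there. A weak solution of the sedimentation problem is a divergence-free $u\in H^1_\loc(\R^d)^d$ that is rigid in $\Ic$ and satisfies
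\begin{equation}\label{eq:weak}
\int_{\R^d}\nabla u:\nabla\zeta=\int_\Ic e\cdot\zeta
\end{equation}
for all compactly supported, divergence-free $\zeta\in H^1(\R^d)^d$ that are rigid in $\Ic$. Let $\Hb$ be the space of stationary divergence-free fields $\psi$ with $\E[|\psi|^2+|\nabla\psi|^2]<\infty$, and let $\Wb\subset\Hb$ consist of those that are rigid in $\Ic$. We define the mean settling speed $\bar V_\infty$ by the dissipation principle
\begin{equation}\label{eq:defV}
\phi\,e\cdot\bar V_\infty e\,:=\,\Ec\,:=\,\sup_{\psi\in\Wb}\E\big[2(\one_\Ic-\phi)\,e\cdot\psi-|\nabla\psi|^2\big].
\end{equation}
The constant $\phi$ subtracted from $\one_\Ic$ accounts for the backflow.

\begin{prop}\label{prop:def}
Assume that $\int\langle y\rangle^{2-d}|h_2(0,y)|\,dy<\infty$. Then $\Ec$ is finite and quadratic in $e$, and $\Ec=\E[|\nabla u|^2]$ for a weak solution $u$ of~\eqref{eq:weak} whose gradient is stationary and centered. Under the assumptions of~\cite[Theorem~1.1]{DG26}, the symmetric matrix $\bar V_\infty$ is the mean settling speed constructed there.
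\end{prop}

\introheading{Cluster coefficients}
For $0\le\mu\le1$, let $\Hc$ be the Hilbert space of decaying divergence-free fields with scalar product
\[(u,v):=\int_{\R^d}\mu\,u\cdot v+\nabla u:\nabla v\]
and norm $\|\cdot\|$. The mass $\mu$ is an infrared cut-off, and we mostly omit it from the notation. For a finite hardcore set $X$, the finite-particle flow $\varphi^X$ is the maximizer of $2\int_{X+B}e\cdot u-\|u\|^2$ among the $u\in\Hc$ that are rigid in $X+B$. Its dissipation is $\Dc(X):=\|\varphi^X\|^2$, and we write $\varphi^x:=\varphi^{\{x\}}$. For any set function $F$, let
\[\delta^XF:=\sum_{S\subset X}(-1)^{\sharp(X\setminus S)}F(S).\]
For $\mu>0$ we define
\begin{align}
\Ec^{(n)}_\mu&:=\int^\circ_{\sharp X=n}(\delta^X\Dc)\,f(X)\,dX,\qquad n\ne2,\label{eq:defEn}\\
\Ec^{(2)}_\mu&:=\int_{\R^d}\Big(\tfrac12\delta^{\{0,y\}}\Dc-(\varphi^0,\varphi^y)\Big)f_2(0,y)\,dy+\int_{\R^d}(\varphi^0,\varphi^y)\,h_2(0,y)\,dy.\label{eq:defE2}
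\end{align}
We shall see that these integrals converge absolutely. When the limit exists, the $n$-particle coefficient is the symmetric matrix given by
\[\phi\,e\cdot\bar V^{(n)}_\infty e:=\lim_{\mu\downarrow0}\Ec_\mu^{(n)}.\]
For $n=1,2$ the limit is obtained by setting $\mu=0$. This gives the Stokes velocity $\bar V_\infty^{(1)}=V_S\Id$, with $V_S=\frac{d-1}{d^2(d-2)}$, and Batchelor's correction $\bar V_\infty^{(2)}$ exactly as in~\cite[Theorem~1.4]{DG26}. Indeed, in the notation of that paper, one has at $\mu=0$
\[\tfrac12\delta^{\{0,y\}}\Dc=|B|\,e\cdot(U_e(y)-V_Se),\qquad(\varphi^0,\varphi^y)=-\int_{\partial B}\varphi^y\cdot\sigma(\varphi^0,\pi^0)\nu.\]

\introheading{Main results}
Diluteness is measured by positive numbers $\lambda_1=\lambda,\lambda_2,\lambda_3,\ldots$ such that
\begin{equation}\label{eq:lambda}
\lambda_j\lambda_k\le C_0\lambda_{j+k},\qquad\lambda_{k+1}\le C_0\lambda_k.
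\end{equation}
One may take $\lambda_k=\lambda^k$. For a strongly mixing process one may also take the multi-point intensities used in~\cite{DG26}; see~\cite[Lemma~1.1]{DG-Ein}.

\begin{theor}\label{th:exp}
Let $N\ge1$ and $\beta>0$. Set $n_*:=2N+4$, or $n_*:=2N+1$ if $\Pc$ is uniformly separated. Under either assumption below, the coefficients $\bar V_\infty^{(n)}$ with $n\le N$ exist and are finite sums of absolutely convergent integrals, involving only $h_1,\ldots,h_n$ and Stokes problems with at most $n$ particles. Write
\[\bar V_\infty=\bar V_\infty^{(1)}+\ldots+\bar V_\infty^{(N)}+E_\infty^{(N)}.\]
\begin{enumerate}[(i)]
\item Assume that $|h(X)|\le C_0\min\{\lambda_{\sharp X},\langle X\rangle^{-2-\beta}\}$ for $2\le\sharp X\le n_*$. Then, for $2\le n\le N$,
\[|\bar V_\infty^{(n)}|\lesssim\tfrac1\lambda\Lambda_n,\qquad|E^{(N)}_\infty|\lesssim\tfrac1\lambda(\Lambda_{N+1}+\ldots+\Lambda_{n_*}),\]
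where $\Lambda_n:=\lambda_n^{\frac\beta{2+\beta}}$ for $n=2,3$, and $\Lambda_n:=\lambda_n^{\frac\beta{2+\beta}}\log^{n-2}(2+\frac1{\lambda_n})$ for $n\ge4$.
\item Assume that $|h(X)|\le C_0\lambda_{\sharp X}\langle X\rangle^{-2-\beta}$ for $2\le\sharp X\le n_*$. Then, for $n\le N$,
\[|\bar V_\infty^{(n)}|\lesssim\tfrac1\lambda\lambda_n,\qquad|E^{(N)}_\infty|\lesssim\tfrac1\lambda\lambda_{N+1}.\]
\end{enumerate}
The constants depend only on $d,N,\beta,C_0$, and also on $\delta$ if one takes $n_*=2N+1$.
\end{theor}

\begin{rem}[Comparison and optimality]\label{rem:opt}
For $N=2$ we have $n_*=8$, so the correlation assumptions are those of~\cite[Theorem~1.4]{DG26}. Under the separation assumed there, five correlation functions suffice. In case~(ii), the error in Batchelor's formula is
\begin{equation}\label{eq:sharp}
|E_\infty^{(2)}|\lesssim\tfrac1\lambda\lambda_3,
\end{equation}
and Proposition~\ref{prop:sharp} shows that this cannot be improved. The bound proved in~\cite{DG26} is $\frac1\lambda\sqrt{\lambda_5}$, and $\frac1\lambda\sqrt{\lambda_6}$ is announced in~\cite[Remark~1.5]{DG26}. One always has $\lambda_3\lesssim\sqrt{\lambda_6}\lesssim\sqrt{\lambda_5}$. If $\lambda_k=\lambda^k$, then~\eqref{eq:sharp} proves the announced $O(\lambda^2)$. For dimers, where $\lambda_k=\lambda^{\lceil k/2\rceil}$, it gives $O(\lambda)$, while both earlier bounds give $O(\lambda^{1/2})$.

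We do not claim optimality in case~(i). There, our estimate can exceed that of~\cite{DG26} by a logarithmic factor when $\lambda_6$ is close to $\lambda_4^2$.
\end{rem}

The second theorem sums the expansion. It requires neither separation nor pointwise decay of correlations.

\begin{theor}\label{th:conv}
There is a constant $M_0$, depending only on $d$, with the following property. Assume that for some $M\ge2M_0$,
\begin{equation}\label{eq:summable}
\sum_{n\ge1}\frac{M^n}{n!}\int_{(\R^d)^{n-1}}|h_n(0,x_2,\ldots,x_n)|\,dx_2\ldots dx_n\le1,
\end{equation}
where the term $n=1$ is $M\lambda$. Then all the coefficients $\bar V^{(n)}_\infty$ exist, and
\[\bar V_\infty=\sum_{n=1}^\infty\bar V_\infty^{(n)},\qquad|\bar V^{(n)}_\infty|\lesssim_d\frac{n^2}\lambda\Big(\frac{M_0}M\Big)^n.\]
\end{theor}

\begin{cor}\label{cor:HS}
There is $\phi_0=\phi_0(d)>0$ such that the mean settling speed of the low-activity hard-sphere Gibbs process with volume fraction $\phi<\phi_0$ is given by a convergent power series,
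\[\bar V_\infty=V_S\Big(1+\sum_{n\ge1}a_n\phi^n\Big)\Id.\]
The first coefficient is Batchelor's: with all flows taken at $\mu=0$,
\[|B|^2V_S\,a_1=\int_{|y|>2}\Big(\tfrac12\delta^{\{0,y\}}\Dc-(\varphi^0,\varphi^y)\Big)dy-\int_{|y|<2}(\varphi^0,\varphi^y)\,dy.\]
\end{cor}

\subsection{Energy identity and random phases}
Let $u_N$ be the cluster expansion of the velocity field, truncated at order $N$. This field balances all forces and torques exactly, and its only defect is that it is not rigid in the particles. Pythagoras' theorem therefore expresses the regularized dissipation as the energy of $u_N$ minus the squared distance from $u_N$ to $\Wb$. The energy of $u_N$ consists of the first $N$ cluster coefficients and of terms with more than $N$ particles. The squared distance is also bounded by terms with more than $N$ particles. The Cauchy--Schwarz inequality responsible for the square-root loss in~\cite{DG26} is not needed.

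Making $u_N$ rigid across a gap of width $\eps$ costs at most a factor $\eps^{-5/2}$. We group the particles into cells of at most three, in such a way that this cost is paid only near four particles connected by gaps of width at most $\eps$. Such quadruples have measure $O(\eps^3)$, so no separation is required.

Convergence of the series cannot be proved by estimating individual diagrams in this way, since the resulting constants grow too fast with the order. We use instead a deterministic energy estimate for separated groups of particles, called polymers, which are inserted with complex probabilities that are exponentially small in their size. A Poisson process of finite sets produces such polymers. It reproduces~\eqref{eq:fh} up to a factor, namely the probability that no other set lies nearby. We cancel this factor exactly by attaching correlated random phases to the particles; see Lemma~\ref{lem:phases}.

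\subsection{Relation to the literature}\leavevmode

\smallskip\noindent{\it Sedimentation.}
The closest work is~\cite{DG26}. We take from it the formulation of the problem, the correlation assumptions, and the principle that an infrared cut-off reveals cancellations at the cut edges of diagrams. The decomposition of cluster terms into irreducible blocks goes back to Felderhof, Ford and Cohen~\cite{FFC} for dielectrics. It was used for sedimentation, at a formal level, by Cichocki, Ekiel-Je\.zewska, Szymczak and Wajnryb~\cite{CESW}. Dissipation principles for suspensions are classical~\cite{KRM}. The case $N=1$ of our energy identity contains the upper bound of Rotne--Prager type~\cite{RP,Luke}.

\smallskip\noindent{\it Close particles.}
For the effective viscosity, uniform separation has been replaced by moment bounds on the gaps~\cite{Due} or on the size of clusters of close particles~\cite{DG-perc}. Our cells borrow from both points of view. Here the required moment bound follows from the boundedness of the densities.

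\smallskip\noindent{\it Summability of cluster expansions.}
Analyticity of homogenized coefficients under Bernoulli perturbations was proved in~\cite{DG16} by means of $\ell^1$--$\ell^2$ energy estimates. Lemma~\ref{lem:complex} is a weighted variant of that idea. For the effective viscosity, the memoir~\cite{DG-Ein} gives expansions to all orders, and summability for random deletion and for dilation of a fixed process. For coefficients depending on a Poisson process, Gevrey regularity in the intensity is obtained in~\cite{DG-Gev}. We know of no earlier convergence result for the settling speed.

\section{Infinite-volume mean settling speed}\label{sec:setting}

In this section we collect the basic properties of finite-particle flows and prove Proposition~\ref{prop:def}. Here and in Section~\ref{sec:cluster}, constants may depend on an upper bound $n_*$ for the number of particles involved. They do not depend on $\mu$ unless we write $\lesssim_\mu$, and they never depend on the gaps between particles.

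\subsection{Finite-particle flows}
For a finite hardcore set $X$, let $W_X\subset\Hc$ be the subspace of fields that are rigid in $X+B$, let $V_X:=W_X^\perp$, and let $Q_X$ be the orthogonal projection onto $V_X$. Define $g^x\in\Hc$ by $(g^x,u)=\int_{B(x)}e\cdot u$, and set $g^X:=\sum_{x\in X}g^x$. Sobolev's inequality gives $\|g^x\|\lesssim_d1$, and
\begin{equation}\label{eq:phiX}
\varphi^X=(1-Q_X)g^X.
\end{equation}
All the geometry that we need is contained in the next lemma, which is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:loc}
Let $u\in H^1_\loc(\R^d)^d$ be divergence-free.
\begin{enumerate}[(a)]
\item Let $X$ be a hardcore set of $n$ points. There is a divergence-free field $\Rc_Xu$, supported in $X+B_{3/2}$, such that $\nabla\Rc_Xu=\nabla u$ in $X+B$ and
\[\|\Rc_Xu\|_{H^1}^2\lesssim_d n^4\sum_{x\in X}\int_{B_{3n}(x)}|\nabla u|^2.\]
\item Let $K\subset\Pc$ have diameter at most $6$ and satisfy $\dist(K,\Pc\setminus K)\ge2+\eps$, where $0<\eps\le1$. There is a divergence-free field $w$, supported in $K+B_2$, such that $\nabla w=\nabla u$ in $K+B$, $w=0$ in $(\Pc\setminus K)+B$, and
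\[\|w\|_{H^1}^2\lesssim_d\eps^{-5/2}\int_{K+B_{14}}|\nabla u|^2.\]
\end{enumerate}
Both constructions are linear in $u$ and commute with translations.
\end{lem}

Set $\rho:=3n_*+14$ and $P_Xu:=\one_{X+B_\rho}\nabla u$, viewed as an operator from $\Hc$ to $L^2$.

\begin{lem}\label{lem:decay}
Let $X$ and $Y$ be hardcore sets of at most $n_*$ points each, which may overlap one another, and let $\ell:=1+\dist(X,Y)$.
\begin{enumerate}[(a)]
\item We have $\|Q_Xu\|\lesssim\|P_Xu\|$. In particular, each $v\in V_X$ is of the form $P_X^*F$ with $\|F\|\lesssim\|v\|$.
\item We have $|(\varphi^x,\varphi^y)|\lesssim\langle x-y\rangle^{2-d}$ and
\[\|P_XP_Y^*\|\lesssim\frac{\ell^{-d}}{1+\mu\ell^2},\qquad\|P_Xg^Y\|+\|P_X\varphi^Y\|\lesssim\frac{\ell^{1-d}}{1+\mu\ell^2}.\]
\item If $\mu>0$ and $v$ is one of $g^Y$, $\varphi^Y$, $P_Y^*F$, then $\int_{\R^d}P_X[v(\cdot-y)]\,dy=0$.
\item If $\mu>0$ and $v\in V_Y$, then $\|v\|_{H^1(B(x))}\lesssim_\mu\|v\|\,(1+\dist(x,Y))^{-d-1}$. For all $\psi\in\Hb$ we have almost surely $(v,\psi)=(v,\Rc_Y\psi)$, and this vanishes if $\psi$ is rigid in $Y+B$.
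\end{enumerate}
\end{lem}

\begin{proof}
Item (a) holds because $u-\Rc_Xu\in W_X$. For (b), let $\Gamma_\mu$ be the kernel with Fourier symbol $(\mu+|\xi|^2)^{-1}(\Id-\xi\otimes\xi/|\xi|^2)$. In terms of the heat kernel $p_t$,
\[\Gamma_\mu=\int_0^\infty\Big(e^{-\mu t}p_t\Id+\frac{1-e^{-\mu t}}\mu\nabla^2p_t\Big)dt,\qquad\text{so that}\qquad|\nabla^k\Gamma_\mu(x)|\lesssim_k\frac{|x|^{2-d-k}}{1+\mu|x|^2}.\]
Now $g^y=\Gamma_\mu\star\one_{B(y)}e$ and $P_Y^*F=-\Gamma_\mu\star\Div(\one_{Y+B_\rho}F)$, while $\varphi^Y-g^Y$ is a bounded element of $V_Y$. This gives (b) and the first part of (d) at large distances. At bounded distances they follow from the bounds in $\Hc$. In (c), the gradient of $v$ is integrable and $v=O(|x|^{-d})$ at infinity, so $\int\nabla v=0$.

Finally, let $\psi\in\Hb$. By the ergodic theorem, $\|\psi\|_{H^1(B_R)}=O(R^{d/2})$ almost surely. A cut-off and the Bogovskii operator on $B_{2R}\setminus B_R$ give a divergence-free $\psi_R$, equal to $\psi$ in $B_R$ and supported in $B_{2R}$, with $\|\psi_R\|_{H^1}=O(R^{d/2})$. The decay of $v$ implies $(v,\psi-\psi_R)=O(R^{-1})$, and $\psi_R-\Rc_Y\psi\in W_Y$ for large $R$. Hence $(v,\psi)=(v,\Rc_Y\psi)$. If $\psi$ is rigid in $Y+B$, then $\Rc_Y\psi\in W_Y$.
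\end{proof}

\begin{lem}\label{lem:limit}
For fixed finite hardcore sets $X,Y,X_1,\ldots,X_k$, the scalar product $(\varphi^X,Q_{X_1}\cdots Q_{X_k}\varphi^Y)$ converges, as $\mu\downarrow0$, to its value at $\mu=0$.
\end{lem}

\begin{proof}
Embed $\Hc$ isometrically in $L^2\times L^2$ by $u\mapsto(\sqrt\mu u,\nabla u)$. Any weak limit as $\mu\downarrow0$ of bounded elements of $W_X$ belongs to the space $W_X$ for $\mu=0$, because the fields are bounded in $L^{2d/(d-2)}$. Conversely, compactly supported fields are dense in the latter space, by the cut-off just used and Hardy's inequality. These two facts imply that the orthogonal projections of $L^2\times L^2$ onto $W_X$ converge strongly. The same holds for $\Hc=W_\varnothing$, and hence for $V_X$. Since $g^x$ is the projection onto $\Hc$ of its own value at $\mu=0$, the claim follows from~\eqref{eq:phiX}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:def}}\label{sec:stat}
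For $0<\mu\le1$, equip $\Hb$ with the scalar product $\sip uv:=\E[\mu u\cdot v+\nabla u:\nabla v]$ and the norm $\st\cdot$. Define $g\in\Hb$ by
\[\sip g\psi=\E[(\one_\Ic-\phi)e\cdot\psi]\qquad\text{for all }\psi\in\Hb.\]
The covariance function of $\one_\Ic$ is $\one_B\star\one_B\star(\lambda\delta_0+h_2(0,\cdot))$. Its averages on large balls tend to $0$, so its spectral measure has no atom at the origin. By the spectral theorem for translations, $g$ is obtained by applying the symbol of $\Gamma_\mu$ to $(\one_\Ic-\phi)e$. As $\nabla\Gamma_\mu$ is integrable with zero integral, we find
\begin{equation}\label{eq:g}
\nabla g=\sum_{x\in\Pc}\nabla g^x,\qquad\st g^2=\lambda\|g^0\|^2+\int_{\R^d}(g^0,g^y)\,h_2(0,y)\,dy.
\end{equation}
The last quantity is bounded uniformly in $\mu$. Letting $\mu\downarrow0$, we deduce that
\[|\E[(\one_\Ic-\phi)e\cdot\psi]|\le C\,\E[|\nabla\psi|^2]^{1/2}.\]
This linear form is thus represented by some $\nabla u$ in the $L^2$-closure of $\{\nabla\psi:\psi\in\Wb\}$. The field $\nabla u$ is linear in $e$, stationary and centered, $u$ is divergence-free and rigid in $\Ic$, and $\Ec=\E[|\nabla u|^2]$.

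Let $\zeta(\cdot;\Pc)$ be a random test field for~\eqref{eq:weak}, bounded in $H^1$ and supported in a fixed ball. Then $\psi:=\int\zeta(\cdot-y;\Pc-y)\,dy$ belongs to $\Wb$. Testing with $\psi$ and using $\int\zeta=0$, we see that~\eqref{eq:weak} holds in expectation. As $\zeta$ is arbitrary, $u$ is almost surely a weak solution. In the setting of~\cite[Theorem~1.1]{DG26}, such a solution is unique up to a constant, and the mean settling speed is defined by $\frac1\phi\E[|\nabla u|^2]$.\qed

\medskip
We also record that, by exchanging two suprema,
\begin{equation}\label{eq:Emu}
\Ec_\mu:=\sup_{\psi\in\Wb}\big(2\sip g\psi-\st\psi^2\big)\ \uparrow\ \Ec\qquad\text{as }\mu\downarrow0.
\end{equation}

\section{Renormalized cluster expansion}\label{sec:cluster}

We now prove Theorem~\ref{th:exp}. Sections~\ref{sec:blocks} and~\ref{sec:chains} give one estimate that covers all the cluster integrals that occur. The truncation error is treated in Sections~\ref{sec:energy} and~\ref{sec:defect}, and optimality in Section~\ref{sec:sharp}.

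Decay is measured by the sum over all trees with vertex set $X$,
\[\tree(X):=\sum_{\text{trees}}\ \prod_{\text{edges }\{x,y\}}\langle x-y\rangle^{-d}.\]
In a tree on $X$, all edges have length at most $\diam X$ and one has length at least $\diam X/\sharp X$. Therefore, for $n\ge2$ and $R\ge1$,
\begin{equation}\label{eq:treeint}
\int^\circ_{\sharp X=n,\ R\le\langle X\rangle<2R}\tree(X)\,dX\lesssim\log^{n-2}(2R).
\end{equation}

\subsection{Expansion into irreducible blocks}\label{sec:blocks}
For a nonempty finite hardcore set $X$, define
\[T(X):=-\sum_{(X_1,\ldots,X_k)}\delta^{X_1}Q\cdots\delta^{X_k}Q,\qquad\tau(X):=\sum_{(X_1,\ldots,X_k)}\delta^{X_1}Q\cdots\delta^{X_{k-1}}Q\,\delta^{X_k}\varphi,\]
where the sums run over ordered partitions of $X$ into $k\ge1$ nonempty sets. The operator $T(X)$ is self-adjoint and equals $Q_XT(X)Q_X$, and $\tau(\{x\})=\varphi^x$. If $\sharp X\ge2$, then $\delta^Xg=0$, so that $\delta^X\varphi$ and $\tau(X)$ belong to $V_X$ by~\eqref{eq:phiX}.

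\begin{lem}\label{lem:blocks}
We have
\begin{equation}\label{eq:blocks}
\delta^X\varphi=\sum_{(X_1,\ldots,X_k)}T(X_1)\cdots T(X_{k-1})\,\tau(X_k),
\end{equation}
and
\begin{equation}\label{eq:blockbound}
\|T(X)\|\lesssim\tree(X)\langle X\rangle^{-d},\qquad\|\tau(X)\|\lesssim\tree(X)\langle X\rangle^{1-d}.
\end{equation}
\end{lem}

\begin{proof}
Let $n=\sharp X$.

\step1 Generating functions.\\
For a function $F$ of $S\subset X$, put $[F]:=\sum_{Y\subset X}t^Y\delta^YF$, where $t^Y=\prod_{x\in Y}t_x$ and the $t_x$ are commuting variables with $t_x^2=0$. If $F$ and $F'$ depend on $S$ through its intersections with two disjoint subsets of $X$, then
\begin{equation}\label{eq:indep}
[FF']=[F][F'].
\end{equation}
By definition, $T(Y)$ and $\tau(Y)$ are the coefficients of $t^Y$ in
\begin{equation}\label{eq:gen}
\mathbf T:=-\sum_{k\ge1}[Q]^k,\qquad\boldsymbol\tau:=\sum_{k\ge1}[Q]^{k-1}[\varphi]=(1-\mathbf T)[\varphi].
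\end{equation}
Hence $[\varphi]=\sum_{k\ge0}\mathbf T^k\boldsymbol\tau$, which is~\eqref{eq:blocks}.

\step2 Reflections between distant groups.\\
Let $G_1,\ldots,G_p$ be the connected components of $X$ for the relation $|x-y|\le L$. For $S\subset X$, set $q_i:=Q_{S\cap G_i}$ and $\varphi_i:=\varphi^{S\cap G_i}$. By Lemma~\ref{lem:decay}, for $i\ne j$, $Y\subset G_i$ and $Y'\subset G_j$,
\begin{equation}\label{eq:aij}
\|Q_YQ_{Y'}\|\le a_{ij}:=C\dist(G_i,G_j)^{-d},\qquad\|Q_Y\varphi^{Y'}\|\lesssim\langle X\rangle\,a_{ij}.
\end{equation}
We fix $L\simeq1$ so large that $a_{ij}\le\frac1{2n}$. A word $i_1\ldots i_l$ with $l\ge1$ is \emph{reduced} if consecutive letters differ. We claim that
\begin{equation}\label{eq:refl}
Q_S=\sum_{\text{reduced}}(-1)^{l-1}q_{i_1}\cdots q_{i_l},\qquad\varphi^S=\sum_{\text{reduced}}(-1)^{l-1}q_{i_1}\cdots q_{i_{l-1}}\varphi_{i_l}.
\end{equation}
The norm of a product of projections is at most the product of the norms of its consecutive pairs, so the first series converges in norm. Its sum $\tilde Q$ has range in $V_S$, and $q_j(1-\tilde Q)=0$ for all $j$ by telescoping. Thus $\tilde Q=Q_S$. The second formula follows from $\varphi^S=(1-Q_S)\sum_j\varphi_j$ and $q_j\varphi_j=0$.

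\step3 Cancellation and conclusion.\\
Insert~\eqref{eq:refl} into~\eqref{eq:gen}. Both $-\mathbf T$ and $\boldsymbol\tau$ become sums over arbitrary words $i_1\ldots i_l$, and over the ways of cutting a word into $k$ reduced pieces. Each term is $(-1)^{l-k}$ times the product of the brackets of the pieces. Suppose that a word is the concatenation of two nonempty words with no common letter. By~\eqref{eq:indep}, adding or removing a cut at the junction only changes the sign, so the total contribution of this word is zero.

Consider one of the remaining words. It contributes to the coefficient of $t^X$ only if it contains all $p$ letters, and only through cuttings with $k\le n$. In particular, at most $n-1$ of its steps repeat a letter. Its contribution to $T(X)$ is a signed sum of $O(l^n)$ products $Q_{Y_1}\cdots Q_{Y_l}$ with $Y_j\subset G_{i_j}$.

If $p\ge2$, the longest step of the word joins two groups at distance $\gtrsim\langle X\rangle$. The parts of the word before and after this step share a letter. The other steps therefore still connect all groups, and so contain a spanning tree. Using~\eqref{eq:aij}, and bounding each further non-repeating step by $\frac1{2n}$, we obtain
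\[\|Q_{Y_1}\cdots Q_{Y_l}\|\lesssim(2n)^{-l}\,\tree(X)\langle X\rangle^{-d}.\]
If $p=1$ this is trivial, since then $l\le n$ and $\langle X\rangle\lesssim1$. There are at most $n^l$ words of length $l$, and the bound on $T(X)$ follows. For $\tau(X)$ the last factor is $\varphi^{Y_l}$, which costs at most one more factor $\langle X\rangle$ by~\eqref{eq:aij}.
\end{proof}

\subsection{Estimate of cluster integrals}\label{sec:chains}
We first introduce the weight that will account for narrow gaps. For a hardcore set $Z$ of four points, let $\eps(Z)$ be the least $\eps\ge0$ such that $Z$ is connected for the relation $|x-y|\le2+\eps$. For hardcore $Z$, set
\[\wt(Z):=\begin{cases}\one_{\diam Z\le6}&\text{if }1\le\sharp Z\le3,\\ \eps(Z)^{-5/2}\one_{\eps(Z)\le1}&\text{if }\sharp Z=4,\end{cases}\]
and let $\wt(Z):=0$ in all other cases. If $\eps(Z)\le\eps\le1$, the three edges of a spanning tree lie in shells of thickness $\eps$. Modulo translations, such sets have measure $O(\eps^3)$. Hence
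\begin{equation}\label{eq:wint}
\int^\circ\wt(Z)\,dZ<\infty.
\end{equation}

Let $k\ge2$, and let $I_1,\ldots,I_k$ be nonempty sets, not necessarily disjoint, with union $\{1,\ldots,n\}$. We exclude the case where $k=2$ and $I_1,I_2$ are both singletons. Writing $X_j:=\{x_i:i\in I_j\}$, we call \emph{chain} a function
\[c(x_1,\ldots,x_n)=\big(\tau(X_1),A_2\cdots A_{k-1}\tau(X_k)\big),\]
where $A_j=T(X_j)$, except for at most one index $j$ for which $A_j=\wt(X_j)P_{X_j}^*P_{X_j}$. We set $c=0$ if some $X_j$ is not hardcore. No condition is imposed between different blocks.

In case (i) of Theorem~\ref{th:exp}, let $\varrho_n(r):=\min\{\lambda_n,r^{-2-\beta}\}$. In case (ii), let $\varrho_n(r):=\lambda_nr^{-2-\beta}$ and $\Lambda_n:=\lambda_n$.

\begin{lem}\label{lem:chain}
Let $c$ be a chain in $2\le n\le n_*$ variables. For $\mu>0$, it is integrable modulo translations. Let $\pi$ be a partition of $\{1,\ldots,n\}$, and let $F=\prod_{H\in\pi}F_H(x_H)$ with each $F_H$ translation invariant and
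\[|F|\lesssim\varrho_n(r),\qquad r:=\max_{H\in\pi}\langle\{x_i:i\in H\}\rangle.\]
Then either $\int^\circ cF=0$ for all $\mu>0$, or $|cF|$ is bounded, uniformly for $0\le\mu\le1$, by a function whose integral modulo translations is $O(\Lambda_n)$.
\end{lem}

\begin{proof}
Set $X:=\{x_1,\ldots,x_n\}$, $R:=\langle X\rangle$, and $\ell_j:=1+\dist(X_j,X_{j+1})$.

\step1 Pointwise bound.\\
Lemmas~\ref{lem:decay} and~\ref{lem:blocks} give, up to the possible factor $\wt(X_j)$,
\begin{equation}\label{eq:chain}
|c|\lesssim b\,b'\prod_{j=1}^k\tree(X_j)\langle X_j\rangle^{-d}\prod_{j=1}^{k-1}\frac{\ell_j^{-d}}{1+\mu\ell_j^2}.
\end{equation}
Here $b=\ell_1$ if $X_1$ is a singleton and $b=\langle X_1\rangle$ otherwise, and $b'$ is defined in the same way at the other end. All our majorants change by bounded factors under unit displacements of the points. By~\eqref{eq:wint}, the factor $\wt(X_j)$ can therefore be integrated first on unit cubes, and we omit it from now on.

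The trees of the blocks, together with the $k-1$ links between consecutive blocks, form a connected graph on $X$. Moreover, $R\lesssim\max_j\langle X_j\rangle+\max_j\ell_j$. Thus~\eqref{eq:chain} implies $|c|\lesssim_\mu\tree(X)R^{-1}$, which is integrable by~\eqref{eq:treeint}.

\step2 Cancellation.\\
Let $I_{\le j}:=I_1\cup\ldots\cup I_j$ and $I_{>j}:=I_{j+1}\cup\ldots\cup I_k$. Suppose that for some $1\le j<k$ these two sets are disjoint and no $H\in\pi$ meets both. Translating all variables in $I_{>j}$ by $y$ leaves $F$ unchanged. It turns $c$ into $(v,v'(\cdot-y))$, where one of $v,v'$ is in the range of some $P_Y^*$ and the other is as in Lemma~\ref{lem:decay}(c). For $\mu>0$ the integral in $y$ vanishes, and we are in the first alternative. From now on, assume that there is no such $j$.

\step3 Absolute convergence.\\
We claim that
\begin{equation}\label{eq:chain2}
|c|\lesssim\tree(X)\,R^{2-d}\,r^d.
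\end{equation}
We have $bb'\le R^2$, and each configuration falls into one of three cases.
\begin{enumerate}[(a)]
\item Some block satisfies $\langle X_j\rangle\gtrsim R$. Its factor $\langle X_j\rangle^{-d}$ gives $|c|\lesssim\tree(X)R^{2-d}$.
\item Some link satisfies $\ell_j\gtrsim R$, and $I_{\le j}\cap I_{>j}\ne\varnothing$. The graph stays connected without this link, and again $|c|\lesssim\tree(X)R^{2-d}$.
\item Some link satisfies $\ell_j\gtrsim R$, and $I_{\le j}\cap I_{>j}=\varnothing$. Then some $H\in\pi$ contains indices $i\in I_{\le j}$ and $i'\in I_{>j}$. We replace the link by the edge $\{x_i,x_{i'}\}$, using $\ell_j^{-d}\lesssim(r/R)^d\langle x_i-x_{i'}\rangle^{-d}$.
\end{enumerate}
This proves~\eqref{eq:chain2}. Since $r\le R$, it follows from~\eqref{eq:treeint} that our majorant of $|cF|$ has integral at most a constant times
\[\sum_{R=1,2,4,\ldots}\log^{n-2}(2R)\,R^{2-d}\sup_{1\le r\le2R}r^d\varrho_n(r).\]
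Let $\beta':=\min\{\beta,d-2\}>0$. In case (ii), the factor after the logarithm is $O(\lambda_nR^{-\beta'})$, so the sum is $O(\lambda_n)$. In case (i), set $R_n:=\lambda_n^{-1/(2+\beta)}$. This factor is then at most a constant times $R_n^{-\beta}\min\{(R/R_n)^2,(R_n/R)^{\beta'}\}$, so the sum is $O(R_n^{-\beta}\log^{n-2}(2+R_n))$.

It remains to remove the logarithm in case (i) when $n=3$. Configurations of types (a) and (b) contribute $O(\lambda_3)$. For type (c) we may assume by symmetry that $I_{\le j}=\{1\}$, $I_{>j}=\{2,3\}$, and $i'=2$. With $y=x_1-x_2$ and $z=x_3-x_2$, we have $b'\lesssim\langle z\rangle$, hence
\[|cF|\lesssim(\langle y\rangle+|z|)^{1-d}\langle z\rangle^{1-d}\varrho_3(\langle y\rangle).\]
Integrating in $z$ and then in $y$ gives $\int\langle y\rangle^{2-d}\varrho_3(\langle y\rangle)\,dy\lesssim\Lambda_3$.
\end{proof}

Under the assumptions of Theorem~\ref{th:exp}, the lemma applies to each term of~\eqref{eq:fh}, by~\eqref{eq:lambda}. Thus every chain in $2\le n\le n_*$ variables satisfies
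\begin{equation}\label{eq:chainf}
\sup_{0<\mu\le1}\Big|\int^\circ c\,f_n\Big|\lesssim\Lambda_n.
\end{equation}

\subsection{Energy identity}\label{sec:energy}
In this subsection $\mu>0$ is fixed. We only use the boundedness of the densities and the assumption of Proposition~\ref{prop:def}.

For a stationary sum over finite subsets of $\Pc$, let $\Av$ denote its mean per unit volume, that is, the expected sum over the subsets whose barycenter lies in $[0,1)^d$. For deterministic translation-invariant $F$ we have $\Av\sum_XF(X)=\int^\circ Ff$. For a translation-covariant family of random fields $G_X$, stationarity gives $\E\sum_XG_X(0)=\Av\sum_X\int_{\R^d}G_X$.

With $g$ as in Section~\ref{sec:stat}, define
\[U_1:=g+\sum_{x\in\Pc}(\varphi^x-g^x),\qquad U_n:=\sum_{Y\subset\Pc,\ \sharp Y=n}\delta^Y\varphi\quad(n\ge2),\qquad u_N:=\sum_{n=1}^NU_n.\]
As in Step~1 above, \eqref{eq:blocks} gives $\|\delta^Y\varphi\|\lesssim_\mu\tree(Y)\langle Y\rangle^{-1}$. By Lemma~\ref{lem:decay}(d) and the hardcore condition, all these sums converge absolutely in $H^1_\loc$, with deterministic bounds. They define elements of $\Hb$, and $\nabla U_1=\sum_x\nabla\varphi^x$ by~\eqref{eq:g}. For $1\le j,k\le n\le j+k$, set
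\begin{equation}\label{eq:Ejkn}
E_{j,k,n}:=\int^\circ_{\sharp X=n,\ X\text{ hardcore}}\ \sum_{\substack{Y\cup Y'=X\\ \sharp Y=j,\ \sharp Y'=k}}(\delta^Y\varphi,\delta^{Y'}\varphi)\,f(X)\,dX,
\end{equation}
with the single exception $E_{1,1,2}:=\int_{\R^d}(\varphi^0,\varphi^y)h_2(0,y)\,dy$. For all other indices, set $E_{j,k,n}:=0$. Apart from $E_{1,1,1}$ and $E_{1,1,2}$, these are finite sums of integrals of chains against $f_n$, by~\eqref{eq:blocks}.

\begin{lem}\label{lem:energy}
We have $\sip{U_j}{U_k}=\sum_nE_{j,k,n}$ and $\Ec_\mu^{(n)}=\sum_{j,k}E_{j,k,n}$. Moreover, with the distance taken in $\Hb$,
\begin{equation}\label{eq:energy}
\Ec_\mu=\sum_{n\le N}\Ec_\mu^{(n)}+\sum_{j,k\le N<n}E_{j,k,n}-\dist(u_N,\Wb)^2.
\end{equation}
\end{lem}

\begin{proof}
For $j\ge2$ and $\psi\in\Hb$, Lemma~\ref{lem:decay}(d) gives
\begin{equation}\label{eq:pair}
\sip{U_j}\psi=\Av\sum_{\sharp Y=j}(\delta^Y\varphi,\Rc_Y\psi),
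\end{equation}
and the analogous formula holds for $U_1-g$. Since $\Rc_Y\psi$ depends only on $\nabla\psi$ near $Y$, we can take $\psi=U_k$ and expand $\nabla U_k$. This proves the first identity when $(j,k)\ne(1,1)$. In the same way,
\[\st{U_1}^2-\st g^2=\Av\sum_{x,y\in\Pc}\big((\varphi^x,\varphi^y)-(g^x,g^y)\big).\]
The summand is an integrable function of $x-y$ with zero integral, by Lemma~\ref{lem:decay}(c). We may thus replace $f_2$ by $h_2$ in the off-diagonal part, and~\eqref{eq:g} settles the case $j=k=1$.

Next, $\Dc(S)=\sum_{Y,Y'\subset S}(\delta^Y\varphi,\delta^{Y'}\varphi)$, and so $\delta^X\Dc=\sum_{Y\cup Y'=X}(\delta^Y\varphi,\delta^{Y'}\varphi)$. This is the second identity.

Finally, if $\psi\in\Wb$, then~\eqref{eq:pair} and its analogue for $U_1-g$ vanish, so $\sip{u_N}\psi=\sip g\psi$. By~\eqref{eq:Emu},
\[\Ec_\mu=\sup_{\psi\in\Wb}\big(\st{u_N}^2-\st{u_N-\psi}^2\big)=\st{u_N}^2-\dist(u_N,\Wb)^2,\]
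and~\eqref{eq:energy} follows from the first two identities.
\end{proof}

The failure of $u_N$ to be rigid can be described as follows. For a finite nonempty $K\subset\Pc$, the sum of $\delta^Y\varphi$ over all $Y\subset\Pc$ with $\sharp(Y\cup K)\le N$ can be grouped according to $Y':=Y\setminus K$. Each group equals
\[\sum_{K'\subset K}\delta^{Y'\cup K'}\varphi=\sum_{S\subset Y'}(-1)^{\sharp(Y'\setminus S)}\varphi^{S\cup K},\]
which is rigid in $K+B$. Consequently,
\begin{equation}\label{eq:rK}
\D(u_N)=\D(r_K)\quad\text{in }K+B,\qquad\text{where}\quad\nabla r_K:=\sum_{Y\subset\Pc:\ \sharp Y\le N<\sharp(Y\cup K)}\nabla\delta^Y\varphi.
\end{equation}

\subsection{Estimate of remainder term}\label{sec:defect}

\begin{lem}\label{lem:defect}
Under the assumptions of Theorem~\ref{th:exp}, uniformly for $0<\mu\le1$,
\[\dist(u_N,\Wb)^2\lesssim\Lambda_{N+1}+\ldots+\Lambda_{n_*}.\]
\end{lem}

\begin{proof}
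We first partition $\Pc$ into cells, and then correct $u_N$ on each cell.

\step1 Construction of cells.\\
For $x\in\Pc$ and $0<t\le1$, let $K_t(x)$ be the connected component of $x$ for the relation $|y-y'|<2+t$. As $f_2$ is a function, almost surely no two balls touch. Thus
\[\eps_x:=\sup\{t\in(0,1]:\sharp K_t(x)\le3\}\]
is positive. The \emph{cell} of $x$ is $K:=K_{\eps_x}(x)=\bigcup_{t<\eps_x}K_t(x)$, which has at most three points. All points of $K$ have the same value $\eps_K$ of $\eps_x$, so the cells form a partition of $\Pc$. They satisfy $\diam K\le6$ and $\dist(K,\Pc\setminus K)\ge2+\eps_K$.

If $\eps_K<1$, then $K_t(x)$ has at least four points for all $t>\eps_K$. By local finiteness, $K$ is then contained in a set $Z\subset\Pc$ of four points with $\eps(Z)\le\eps_K$. If $\eps_K=1$, we take $Z=K$. In both cases,
\begin{equation}\label{eq:cellw}
\eps_K^{-5/2}\le\sum_{Z:\ K\subset Z\subset\Pc}\wt(Z).
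\end{equation}

\step2 Correction.\\
For each cell $K$, let $w_K$ be obtained by applying Lemma~\ref{lem:loc}(b) to $r_K$, and let $w:=\sum_Kw_K$. This field is stationary and divergence-free, and $u_N-w$ is rigid in $\Ic$ by~\eqref{eq:rK}. The supports of the $w_K$ have bounded overlap, so~\eqref{eq:cellw} gives
\[\dist(u_N,\Wb)^2\le\st w^2\lesssim\Av\sum_{K\text{ cell}}\eps_K^{-5/2}\|P_Kr_K\|^2\le\Av\sum_{Z\subset\Pc}\ \sum_{\varnothing\ne K\subset Z}\wt(Z)\|P_Zr_K\|^2.\]
The last expression no longer refers to cells. We expand the square as a sum of terms $\wt(Z)(\delta^Y\varphi,P_Z^*P_Z\delta^{Y'}\varphi)$, insert~\eqref{eq:blocks}, and sort the terms by the coincidences between the points of $Y,Y',Z$. The result is a finite sum of integrals of chains against $f_n$, where
\[N+1\le\sharp(Y\cup K)\le n=\sharp(Y\cup Y'\cup Z)\le2N+4.\]
The claim follows from~\eqref{eq:chainf}. If $\Pc$ is uniformly separated, we use singletons as cells, with $\eps=\min\{2\delta,1\}$ and $Z=K$. Then $n\le2N+1$.
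\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
By Lemma~\ref{lem:decay}(b), $|E_{1,1,2}|\lesssim\int\langle y\rangle^{2-d}|h_2(0,y)|\,dy\lesssim\Lambda_2$. Together with~\eqref{eq:chainf}, this gives $|E_{j,k,n}|\lesssim\Lambda_n$ for $2\le n\le n_*$. Lemmas~\ref{lem:energy} and~\ref{lem:defect} then yield, uniformly in $\mu$,
\[|\Ec_\mu^{(n)}|\lesssim\Lambda_n,\qquad\Big|\Ec_\mu-\sum_{n\le N}\Ec_\mu^{(n)}\Big|\lesssim\Lambda_{N+1}+\ldots+\Lambda_{n_*}.\]
Expand $\Ec_\mu^{(n)}$ by means of~\eqref{eq:blocks} and~\eqref{eq:fh}, and discard the terms that fall under the first alternative of Lemma~\ref{lem:chain}. By Lemma~\ref{lem:limit} and dominated convergence, each remaining integral tends to the same integral at $\mu=0$, which converges absolutely. We conclude by~\eqref{eq:Emu}, using also~\eqref{eq:lambda} in case~(ii).

For $n=2$, one can also pass to the limit directly in~\eqref{eq:defE2}. Indeed, the bracket in its first integral equals $-\frac12\|Q_{\{0,y\}}(\varphi^0+\varphi^y)\|^2$, which is $O(\langle y\rangle^{2-2d})$ by~\eqref{eq:refl}.
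\end{proof}

\subsection{Optimality of the error in Batchelor's formula}\label{sec:sharp}

\begin{prop}\label{prop:sharp}
There is a family of uniformly separated processes with finite range of dependence and intensities $\lambda\downarrow0$, which satisfy assumption~(ii) of Theorem~\ref{th:exp} with $\lambda_k=\lambda^k$ and a fixed constant $C_0$, such that $|E_\infty^{(2)}|\gtrsim\lambda^2$.
\end{prop}

\begin{proof}
We find triples with a nonzero three-body dissipation and build a process from them.

\step1 Three nearly aligned spheres.\\
Let $\mu=0$, let $s$ be large, and let $X$ consist of one point in each of $B(-se),B,B(se)$. We have $\Dc(S)=\sum_{x,z\in S}(\varphi^x,(1-Q_S)\varphi^z)$. Applying~\eqref{eq:refl} with singleton groups, we find
\[\delta^X\Dc=-\sum_{(x,y,z)}(\varphi^x,Q_{\{y\}}\varphi^z)+O(s^{2-3d}),\]
where the sum runs over the six orderings of $X$. In $B_\rho(y)$ we have $\nabla\varphi^z=\pm|y-z|^{1-d}A+O(s^{-d})$. Here the sign is that of $e\cdot(y-z)$, and $A:=|B|\nabla(\Gamma_0e)(e)$ is a nonzero multiple of $\Id-d\,e\otimes e$. The linear field $\xi\mapsto A\xi$ is not rigid, so $c_0:=\|Q_{\{0\}}\Rc_{\{0\}}(A\xi)\|^2>0$. Distinguishing whether $y$ is the middle point or not, we obtain
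\[\delta^X\Dc=2c_0(1-2^{2-d})s^{2-2d}+O(s^{1-2d}).\]
We fix $s$ so large that this is positive for all such $X$.

\step2 The process.\\
Start from a Poisson process of intensity $q$, and delete each point that has another one within distance $10s$. Replace each remaining point $y$ by three independent uniform points in $B(y-se),B(y),B(y+se)$. The resulting correlation functions are bounded and vanish on sets of large diameter. As $q\downarrow0$, we have uniformly $h_1,h_2=O(q)$ and $h_3=q\,\theta+O(q^2)$, where $\theta\ge0$ is nonzero and supported on translates of the triples of Step~1. By Lemma~\ref{lem:chain} and multilinearity,
\[\Ec^{(3)}:=\lim_{\mu\downarrow0}\Ec^{(3)}_\mu=q\int^\circ(\delta^X\Dc)\,\theta(X)\,dX+O(q^2).\]
We fix $q$ such that $\Ec^{(3)}>0$. Now keep each particle independently with probability $p$. This multiplies $h_k$ by $p^k$, so the assumptions hold uniformly in $p$. Theorem~\ref{th:exp} with $N=3$ gives $\phi\,e\cdot E_\infty^{(2)}e=p^3\Ec^{(3)}+O(p^4)$, while $\phi\simeq\lambda\simeq p$.
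\end{proof}

\section{Convergence of the cluster expansion}\label{sec:conv}

Theorem~\ref{th:conv} will be deduced from the next proposition. In this section, constants depend only on~$d$. In view of Corollary~\ref{cor:HS} we allow complex correlation functions. We complexify $\Hc$, extending $(\cdot,\cdot)$ bilinearly, so that $\|u\|^2=(u,\bar u)$.

\begin{prop}\label{prop:geom}
There is $M_0=M_0(d)$ with the following property. Let $(h_n)_n$ be bounded, symmetric, translation-invariant complex functions that satisfy~\eqref{eq:summable} with $M\ge M_0$. Define $f$ by~\eqref{eq:fh} and $E_{j,k,n}$ as in Section~\ref{sec:energy}. Then, for all $j,k,n$ and $0<\mu\le1$,
\[|E_{j,k,n}|\lesssim(M_0/M)^n.\]
\end{prop}

\subsection{Energy estimate with complex weights}

\begin{lem}\label{lem:complex}
There is $\kappa=\kappa(d)\in(0,\frac12]$ with the following property. Let $\gamma_1,\ldots,\gamma_p$ be nonempty finite hardcore sets at mutual distance at least $3$. For each $i$, let $\nu_i$ be a complex measure of total mass $1$ on pairs $(S_i,S_i')$ of subsets of $\gamma_i$, whose total variation outside $(\varnothing,\varnothing)$ is at most $\kappa^{\sharp\gamma_i}$. Then, with $\nu=\bigotimes_i\nu_i$, $S=\bigcup_iS_i$, and $S'=\bigcup_iS_i'$,
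\[\Big|\int(\varphi^S,\varphi^{S'})\,d\nu\Big|\lesssim p+\Big\|\int g^S\,d\nu\Big\|^2+\Big\|\int g^{S'}d\nu\Big\|^2.\]
\end{lem}

\begin{proof}
Set $n_i:=\sharp\gamma_i$.

\step1 Reduction to two-point measures.\\
Let $\alpha_i$ be the total variation of $\nu_i$ outside $(\varnothing,\varnothing)$; we may assume that $\alpha_i>0$. Independently for each $i$, draw a pair $(S_i,S_i')\ne(\varnothing,\varnothing)$ with probability $|\nu_i(S_i,S_i')|/\alpha_i$. Let $a_i$ have modulus $\alpha_i$ and the same argument as $\nu_i(S_i,S_i')$. Then $\nu_i$ is the expectation of
\begin{equation}\label{eq:two}
(1-a_i)\delta_{(\varnothing,\varnothing)}+a_i\delta_{(S_i,S_i')},\qquad|a_i|\le\kappa^{n_i}.
\end{equation}
Since $\|a_ig^{S_i}\|\lesssim n_i\kappa^{n_i}\lesssim1$, independence gives $\E\|\sum_ia_ig^{S_i}\|^2\le\|\int g^Sd\nu\|^2+Cp$, and likewise for $S'$. It thus suffices to treat measures of the form~\eqref{eq:two}.

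\step2 Parseval identity.\\
For a function $F$ of $J\subset\{1,\ldots,p\}$ and for $I\subset\{1,\ldots,p\}$, set
\[F_I:=\Big(\prod_{i\in I}\partial_{a_i}\Big)\sum_JF(J)\prod_{i\in J}a_i\prod_{i\notin J}(1-a_i),\qquad\mathsf N(F)^2:=\sum_I\eps^I\|F_I\|^2,\]
where $\eps_i:=2\kappa^{n_i}$ and $\eps^I:=\prod_{i\in I}\eps_i$. Let $\Phi(J)$ and $\Phi'(J)$ be the flows with particles at $\bigcup_{i\in J}S_i$ and at $\bigcup_{i\in J}S_i'$. Then
\[\int(\varphi^S,\varphi^{S'})\,d\nu=\sum_I\ \prod_{i\in I}a_i(1-a_i)\ (\Phi_I,\Phi'_I),\]
as one checks for $p=1$ and then tensorizes. The right-hand side is at most $\mathsf N(\Phi)\mathsf N(\Phi')$ in modulus. Write $\Phi=G+v$ with $G(J):=\sum_{i\in J}g^{S_i}$. We have $G_\varnothing=\sum_ia_ig^{S_i}$, $G_{\{i\}}=g^{S_i}$, and $G_I=0$ otherwise. Hence $\mathsf N(G)^2\lesssim\|\int g^Sd\nu\|^2+p$, and it remains to prove
\begin{equation}\label{eq:Nv}
\mathsf N(v)\lesssim\mathsf N(G)+\sqrt p.
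\end{equation}

\step3 Proof of~\eqref{eq:Nv}.\\
Let $\Rc_i:=\Rc_{\gamma_i}$. The sets $O_i:=\gamma_i+B_{3/2}$ are disjoint, and $v(J)$ is orthogonal to all fields that are rigid in $\bigcup_{i\in J}S_i+B$. Therefore, for all $u\in\Hc$,
\[(v(J),u)=\sum_i(v(J),\Rc_iu),\qquad\text{and}\qquad(v(J),\Rc_iu)=0\quad\text{if $i\notin J$ or $u\in W_{S_i}$}.\]
The vanishing for $i\notin J$ implies $(v_I,\Rc_iu)=a_i(v_{I\cup i},\Rc_iu)$ for $i\notin I$. Hence
\begin{equation}\label{eq:Nv2}
\mathsf N(v)^2=\sum_i\sum_{I\not\ni i}\eps^I\Big(v_{I\cup i},\Rc_i\big(a_i\bar v_I+\eps_i\bar v_{I\cup i}\big)\Big).
\end{equation}
For $i\notin I$, the field $\Phi_I+(1-a_i)\Phi_{I\cup i}$ is the value of $\Phi_I$ at $a_i=1$, so it belongs to $W_{S_i}$. Inside $\Rc_i$ in~\eqref{eq:Nv2}, we may thus replace $v_{I\cup i}$ by $-G_{I\cup i}-(1-a_i)^{-1}\Phi_I$. Denoting by $\|\cdot\|_{O_i}$ the energy norm restricted to $O_i$, we get
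\begin{equation}\label{eq:Nv3}
\mathsf N(v)^2\lesssim\sum_i\sum_{I\not\ni i}\eps^I\eps_i\|v_{I\cup i}\|_{O_i}\Big(\|\Rc_iv_I\|+\|\Rc_i\Phi_I\|+\|\Rc_iG_{I\cup i}\|\Big).
\end{equation}
As the $O_i$ are disjoint, $\sum_i\sum_{I\not\ni i}\eps^I\eps_i\|v_{I\cup i}\|_{O_i}^2\le\mathsf N(v)^2$. Next, a ball of radius $3n$ contains $O(n^d)$ points of the hardcore set $\bigcup_i\gamma_i$. Lemma~\ref{lem:loc}(a) therefore gives, for all $u\in\Hc$,
\[\sum_i\eps_i\|\Rc_iu\|^2\lesssim\sum_{n\ge1}\kappa^nn^{4+d}\|u\|^2\lesssim\kappa\|u\|^2.\]
Finally, $G_{I\cup i}=0$ unless $I=\varnothing$, and $\sum_i\eps_i\|\Rc_ig^{S_i}\|^2\lesssim\sum_i\kappa^{n_i}n_i^7\lesssim p$. The Cauchy--Schwarz inequality in~\eqref{eq:Nv3} now yields
\[\mathsf N(v)\lesssim\sqrt\kappa\,\big(\mathsf N(v)+\mathsf N(G)\big)+\sqrt p.\]
For $\kappa$ small enough, this implies~\eqref{eq:Nv}.
\end{proof}

\subsection{Polymer representation of the densities}
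Let $h$ be as in Proposition~\ref{prop:geom}. Let $\Xi$ be a Poisson process of nonempty finite sets $H\subset\R^d$ with intensity measure
\[m(dH):=(M/4)^{\sharp H}|h(H)|\,dH.\]
Set $\Nc_Z:=\{H:\dist(H,Z)<3\}$ and $\Nc_x:=\Nc_{\{x\}}$. Since $n^2\le4^n$, assumption~\eqref{eq:summable} gives
\begin{equation}\label{eq:b}
b:=m(\Nc_0)\le|B_3|,\qquad\int_{\R^d}m(\Nc_0\cap\Nc_y)\,dy\le|B_3|^2.
\end{equation}
Connect two sets of $\Xi$ if their distance is less than $3$. A \emph{polymer} is the union $\gamma$ of the sets in a finite connected component, provided that this union is hardcore. Distinct polymers are at distance at least $3$.

We now define the phases. Let $\varsigma(d\theta):=\frac1{2\pi}\cot^2(\frac\theta2)\,d\theta$ on $(-\pi,\pi)$, which is a symmetric measure with finite second moment. Since $\cot^2=\sin^{-2}-1$, the formula for the integral of the Fej\'er kernel gives
\begin{equation}\label{eq:fejer}
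\int(1-\cos k\theta)\,\varsigma(d\theta)=2|k|-\one_{k\ne0},\qquad k\in\mathbb Z.
\end{equation}
Let $\tilde\Pi$ be a compensated Poisson measure with intensity $m\otimes\varsigma$, independent of $\Xi$, and let $\Theta$ be a measurable version of the real random field
\[\Theta(x):=\int\one_{H\in\Nc_x}\,\theta\ \tilde\Pi(dH,d\theta).\]
By the L\'evy--Khintchine formula and~\eqref{eq:fejer}, for all finite $Z$ and all $x,y$,
\begin{equation}\label{eq:Theta}
\E\prod_{x\in Z}e^{2b+i\Theta(x)}=e^{m(\Nc_Z)},\qquad\E\,e^{i\Theta(x)-i\Theta(y)}=e^{-m(\Nc_x\triangle\Nc_y)}.
\end{equation}
The first identity says that a bounded random field has the \emph{inverse} of a void probability as its moments. We give each polymer the weight
\[\omega_\gamma:=\prod_{H\in\Xi,\ H\subset\gamma}\frac{h(H)}{|h(H)|}\ \prod_{x\in\gamma}\frac4Me^{2b+i\Theta(x)},\qquad\text{so that}\quad|\omega_\gamma|=\Big(\frac{4e^{2b}}M\Big)^{\sharp\gamma}.\]

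\begin{lem}\label{lem:phases}
Let $F$ be a bounded function supported on the nonempty hardcore subsets of a bounded set. Then, summing over finite families $\mathcal F$ of polymers,
\[\int F(Z)f(Z)\,dZ=\E\bigg[\sum_{\mathcal F}F\Big(\bigcup_{\gamma\in\mathcal F}\gamma\Big)\prod_{\gamma\in\mathcal F}\omega_\gamma\bigg].\]
\end{lem}

\begin{proof}
The sets of $\Xi$ are almost surely disjoint. A finite family of polymers is the same thing as a finite family $\{H_1,\ldots,H_k\}\subset\Xi$ whose union $Z$ is hardcore, and such that no other set of $\Xi$ lies in $\Nc_Z$. By the multivariate Mecke formula~\cite[Theorem~4.4]{LP}, the right-hand side equals
\[\sum_{k\ge1}\frac1{k!}\int F(Z)\,e^{-m(\Nc_Z)}\,\E\Big[\prod_{x\in Z}e^{2b+i\Theta(x)}\Big]\prod_{j=1}^kh(H_j)\,dH_j,\qquad Z=\bigcup_jH_j.\]
The two middle factors cancel by~\eqref{eq:Theta}, and what remains is $\int Ff$ by~\eqref{eq:fh}.
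\end{proof}

\subsection{Proof of Proposition~\ref{prop:geom}}
Set $M_0:=32e^{2|B_3|}/\kappa$ and fix $\mu>0$. We work in the flat box $\Box_L:=[0,L]\times[0,L^2]^{d-1}$, whose short side is parallel to $e$. With this shape, the mean weight of the suspension is balanced by the pressure as $L\uparrow\infty$. Consider the polynomial
\[G_L(r,s,t):=\int_{Z\subset\Box_L,\ Z\text{ hardcore}}r^{\sharp Z}\sum_{Y\cup Y'=Z}s^{\sharp Y}t^{\sharp Y'}(\delta^Y\varphi,\delta^{Y'}\varphi)\,f(Z)\,dZ,\]
and let $|r|=M/M_0$ and $|s|=|t|=1$.

\step1 Reduction to isolated particles.\\
Apply Lemma~\ref{lem:phases} and write out the differences $\delta^Y$ and $\delta^{Y'}$. This gives
\[G_L=\E\int(\varphi^S,\varphi^{S'})\,d\nu,\]
where $\nu$ is the product, over the polymers $\gamma\subset\Box_L$, of the measures
\[\nu_\gamma(S,S'):=\one_{S=S'=\varnothing}+\omega_\gamma r^{\sharp\gamma}\sum_{\substack{Y\supset S,\ Y'\supset S'\\ Y\cup Y'=\gamma}}s^{\sharp Y}t^{\sharp Y'}(-1)^{\sharp(Y\setminus S)+\sharp(Y'\setminus S')}.\]
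In the second term, summing over $S'$ forces $Y'=\varnothing$, hence $Y=\gamma$, and a further sum over $S$ gives zero. So $\nu_\gamma$ has mass $1$, and
\[\int g^S\,d\nu_\gamma=\omega_\gamma(rs)^{\sharp\gamma}\delta^\gamma g,\]
which vanishes unless $\gamma$ is a single point. The same holds for $S'$. The total variation of the second term is at most $|\omega_\gamma|(8|r|)^{\sharp\gamma}\le\kappa^{\sharp\gamma}$. There are $O(|\Box_L|)$ polymers in $\Box_L$, so Lemma~\ref{lem:complex} gives
\[|G_L|\lesssim|\Box_L|+\E\Big\|\sum_{x\in\Box_L:\ \{x\}\text{ is a polymer}}r\,\omega_{\{x\}}g^x\Big\|^2.\]

\step2 Energy of isolated particles.\\
Expand the square. The diagonal terms contribute $O(|\Box_L|)$. By the Mecke formula and~\eqref{eq:Theta}, the other terms contribute
\[|rh_1|^2\iint_{\Box_L\times\Box_L}(g^x,g^y)\,\one_{|x-y|\ge3}\exp\Big(4b-m(\Nc_x\cup\Nc_y)-m(\Nc_x\triangle\Nc_y)\Big)dx\,dy.\]
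The exponent equals $3m(\Nc_x\cap\Nc_y)$. By~\eqref{eq:b}, the factor multiplying $(g^x,g^y)$ thus differs from $1$ by a function of $x-y$ with bounded $L^1$ norm. Since $|(g^x,g^y)|\lesssim1$ and $|rh_1|\le1$, we obtain
\[|G_L|\lesssim|\Box_L|+\Big\|\int_{\Box_L}g^x\,dx\Big\|^2\lesssim|\Box_L|+\frac1\mu\int_{\R^d}\frac{|\xi'|^2}{|\xi|^2}|\widehat{\one}_{\Box_L}(\xi)|^2\,d\xi,\]
where $\xi'$ is the component of $\xi$ orthogonal to $e$. After the change of variables $\xi=(\eta_1/L,\eta'/L^2)$, dominated convergence shows that the last integral is $o(|\Box_L|)$. Hence
\[\limsup_{L\uparrow\infty}\ \sup_{r,s,t}\ |\Box_L|^{-1}|G_L(r,s,t)|\lesssim1,\]
with a constant that does not depend on $\mu$.

\step3 Conclusion.\\
Let $(j,k,n)\ne(1,1,2)$. The integrand in~\eqref{eq:Ejkn} is integrable modulo translations, by Lemma~\ref{lem:chain}. The coefficient of $r^ns^jt^k$ in $|\Box_L|^{-1}G_L$ therefore converges to $E_{j,k,n}$, and Cauchy's estimate gives the claim. Finally, $|E_{1,1,2}|\lesssim\int|h_2(0,\cdot)|\le2M^{-2}$.\qed

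\subsection{Proof of Theorem~\ref{th:conv}}
Fix $\mu>0$. Assumption~\eqref{eq:summable} implies that of Proposition~\ref{prop:def}, so Section~\ref{sec:energy} applies for all $N$. By Lemma~\ref{lem:energy} and Proposition~\ref{prop:geom},
\[\st{U_N}^2=\sum_{n=N}^{2N}E_{N,N,n}\lesssim2^{-N}.\]
Thus $u_N$ converges in $\Hb$. To see that the limit is rigid, we apply~\eqref{eq:rK} with $K=\{x\}$ and $N\ge2$. In $B(x)$ it reads
\[\D(u_N)=\D(U_N-U_N^x),\qquad U_N^x:=\sum_{Y\subset\Pc:\ x\in Y,\ \sharp Y=N}\delta^Y\varphi,\]
where the last sum converges absolutely in $\Hc$. Two sets of $N$ points whose union has $n$ points have $2N-n$ points in common. Hence
\[\E\big[\one_\Ic|\!\D(u_N)|^2\big]\le2\st{U_N}^2+2\Av\sum_{x\in\Pc}\|U_N^x\|^2=2\sum_{n=N}^{2N}(1+2N-n)E_{N,N,n}\lesssim N2^{-N}.\]
The limit of $u_N$ therefore belongs to $\Wb$, and $\dist(u_N,\Wb)\to0$. Letting $N\uparrow\infty$ in~\eqref{eq:energy}, we obtain
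\begin{equation}\label{eq:series}
\Ec_\mu=\sum_{n\ge1}\Ec_\mu^{(n)},\qquad|\Ec_\mu^{(n)}|\lesssim n^2(M_0/M)^n.
\end{equation}

It remains to let $\mu\downarrow0$. The functions $p\mapsto\sum_np^n\Ec_\mu^{(n)}$ are holomorphic and uniformly bounded in the disc $|p|<\frac32$. Keeping each particle independently with probability $p\in(0,1]$ multiplies $h_n$ by $p^n$, and so preserves~\eqref{eq:summable}. By~\eqref{eq:series} and~\eqref{eq:Emu} for the thinned process, these functions converge as $\mu\downarrow0$ at every $p\in(0,1]$. By Vitali's theorem, each coefficient $\Ec_\mu^{(n)}$ converges. We can now pass to the limit in~\eqref{eq:series}.\qed

\section{The hard-sphere gas and interpretation of the results}

\subsection{Proof of Corollary~\ref{cor:HS}}
We use the following classical facts; see~\cite[Chapter~4]{Rue} and~\cite{Pen}. For small activity $z>0$, the Gibbs process of hard unit spheres is unique and invariant under isometries, and its correlation functions are given by the Mayer series
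\[h_n^z(x_1,\ldots,x_n)=\sum_{k\ge0}\frac{z^{n+k}}{k!}\int\mathsf u_{n+k}(x_1,\ldots,x_{n+k})\,dx_{n+1}\ldots dx_{n+k}.\]
Here $\mathsf u_l$ is the sum, over connected graphs on $\{1,\ldots,l\}$, of the product over edges of $-\one_{|x_i-x_j|<2}$. Moreover, $|\mathsf u_l|$ is at most the number of trees on $\{x_1,\ldots,x_l\}$ whose edges are all shorter than $2$.

There are $l^{l-2}\le e^ll!$ trees on $l$ points, and $(n+k)!\le2^{n+k}n!\,k!$. So there is $z_0>0$ such that $z\mapsto h_n^z(0,\cdot)$ is holomorphic for complex $|z|<z_0$, with values in $L^1\cap L^\infty$, and
\[\int|h_n^z(0,\cdot)|\le n!\,(C|z|)^n.\]
Thus~\eqref{eq:summable} holds with $M=(2C|z|)^{-1}$, and $M\ge2M_0$ after decreasing $z_0$.

For $\mu>0$, each $E_{j,k,n}$ is holomorphic in $z$. By Proposition~\ref{prop:geom}, the sum $\sum_n\Ec_\mu^{(n)}$ is holomorphic in the disc $|z|<z_0$ and bounded uniformly in $\mu$. For real $z>0$ it equals $\Ec_\mu$ by~\eqref{eq:series}, and so converges to $\Ec$. By Vitali's theorem, $\Ec$ extends holomorphically to the disc, and
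\[\Ec=\phi V_S+\phi\,e\cdot\bar V_\infty^{(2)}e+O(z^3).\]
The function $\phi=|B|h_1^z=|B|z+O(z^2)$ has a holomorphic inverse near $0$, so $\Ec/\phi$ is analytic in $\phi$. The matrix $\bar V_\infty$ is scalar by isotropy. Finally, $h_2^z(0,\cdot)=-\lambda^2\one_{B_2}+O(\lambda^3)$ in $L^1$, and the formula for $a_1$ follows from~\eqref{eq:defE2}.\qed

\subsection{The virial series}
The function $\bar V_\infty/V_S$ is known in physics as the sedimentation coefficient. In three dimensions, Batchelor~\cite{Bat} evaluated the two-sphere integral numerically and found $a_1\approx-6.55$; the identification of his integral with~\eqref{eq:defE2} is made in~\cite[Appendix~A]{DG26}. That integral runs over all pairs up to contact, so it pertains to an ensemble without a minimal gap. The formal three-particle calculation of~\cite{CESW} continues the series as $1-6.546\,\phi+21.918\,\phi^2+\ldots$. We have not verified these numerical values. Corollary~\ref{cor:HS} shows that the expansion which they presuppose is valid: it contains no logarithms or fractional powers of $\phi$, it converges, and its sum is the mean settling speed.

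Our radius of convergence is small, and we have not tried to optimize it. Also, when particles are not uniformly separated, we work with the variational definition~\eqref{eq:defV}. We do not address in that case the uniqueness of the infinite-volume flow or the large-container limit, both of which are established in~\cite{DG26} for separated particles.

\appendix
\section{Localization of divergence-free fields}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Both fields are obtained by cutting off a vector potential.

\step1 Vector potential.\\
By the Bogovskii operator, a divergence-free $v\in H^1(B)^d$ extends linearly and boundedly to a divergence-free field in $H_0^1(B_2)^d$. The skew-symmetric matrix field $A_{ij}:=\triangle^{-1}(\partial_jv_i-\partial_iv_j)$ satisfies $\Div A=v$ and $\|A\|_{H^2(B)}\lesssim\|v\|_{H^1(B)}$. By scaling and Poincar\'e's inequality, on any ball $B'$ of radius $r\ge1$ we thus find a skew-symmetric $A$, linear in $u$, such that
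\begin{equation}\label{eq:pot}
\Div A=u-\fint_{B'}u\quad\text{in }B',\qquad\|A\|_{H^2(B')}\lesssim r^2\|\nabla u\|_{L^2(B')}.
\end{equation}
For $\chi\in C_c^\infty(B')$, the field $\Div(\chi A)$ is divergence-free. It has the same gradient as $u$ in any open set where $\chi=1$, and it vanishes in any open set where $\chi=0$.

\step2 Proof of (a).\\
Let $\gamma$ be a connected component of $X$ for the relation $|x-y|<3$, and let $x_\gamma$ be its first point in lexicographic order. Then $\gamma+B_{3/2}\subset B_{3n}(x_\gamma)$. Let $A_\gamma$ be given by~\eqref{eq:pot} on this ball. Mollifying the indicator of $\gamma+B_{5/4}$ at a fixed scale gives $\chi_\gamma\in C^\infty_c(\gamma+B_{3/2})$, equal to $1$ in $\gamma+B$, with bounded derivatives. The field $\Rc_Xu:=\sum_\gamma\Div(\chi_\gamma A_\gamma)$ has the required properties, as its terms have disjoint supports.

\step3 Proof of (b).\\
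Let $B'$ be the ball of radius $8$ around the barycenter of $K$, so that $K+B_2\subset B'\subset K+B_{14}$, and let $A$ be given by~\eqref{eq:pot}. Set $a_x(\xi):=|\xi-x|^2-1$. For $x\in K$ and $y\in\Pc\setminus K$ with $|x-y|<3$, and with $o:=\frac12(x+y)$, we have
\[\sigma_{xy}(\xi):=a_x(\xi)+a_y(\xi)\ge2|\xi-o|^2+2\eps,\qquad a_x(\xi)-a_y(\xi)=2(\xi-o)\cdot(y-x).\]
Choose a smooth $\vartheta$ with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[1,\infty)$, and choose $\eta\in C_c^\infty(B_2)$ with $\eta=1$ in $B$. Define
\[\vartheta_{xy}:=\vartheta\Big(\frac{a_x}{\sigma_{xy}}\Big),\qquad\chi:=1-\prod_{x\in K}\Big(1-\eta(\cdot-x)\prod_{y\in\Pc\setminus K:\ |x-y|<3}\vartheta_{xy}\Big).\]
We have $\vartheta_{xy}=1$ in $B(x)$ and $\vartheta_{xy}=0$ in $B(y)$. Hence $\chi=1$ in $K+B$ and $\chi=0$ in all other particles. We take $w:=\Div(\chi A)$.

The number of factors in $\chi$ is bounded. The derivatives of $\vartheta_{xy}$ vanish outside the set $\{|a_x-a_y|\le\sigma_{xy}\}$, and in $B'$ they satisfy $|\nabla\vartheta_{xy}|^2+|\nabla^2\vartheta_{xy}|\lesssim\sigma_{xy}^{-2}$. For $s\lesssim1$, let $N_s$ be the part of this set in $B'$ where $\sigma_{xy}\le s$. It is contained in a cylinder with axis $y-x$, height $O(s)$, and radius $O(\sqrt s)$. Functions in $H^1$ have traces in $L^{2(d-1)/(d-2)}$ on hyperplanes. H\"older's inequality on each cross-section of the cylinder therefore gives
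\[\int_{N_s}|A|^2+|\nabla A|^2\lesssim s\cdot s^{1/2}\,\|A\|_{H^2(B')}^2.\]
Summing over dyadic $s$ with $\eps\le s\lesssim1$, we conclude that
\[\|w\|_{H^1}^2\lesssim\Big(1+\sum_ss^{-4}s^{3/2}\Big)\|A\|_{H^2(B')}^2\lesssim\eps^{-5/2}\int_{B'}|\nabla u|^2.\qedhere\]
\end{proof}

\end{document}
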